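\documentclass{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\mZ}{\mathbb Z}
\newcommand{\mF}{\mathbb F}
\newcommand{\mR}{\mathbb R}
\newcommand{\cU}{\mathcal U}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cN}{\mathcal N}
\newcommand{\und}[1]{\underline{#1}}
\newcommand{\tp}{^{\mathsf T}}

\begin{document}
\title{On Hadamard difference sets and Lander's conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A difference set in a group $G$ is called Hadamard if its order equals $|G|/4$. We prove that for a finite group $K$, there is an abelian $2$-group $P$ such that $K\times P$ contains a Hadamard difference set if and only if the odd part of $|K|$ is a square. Taking $K$ to be cyclic, we disprove Lander's conjecture for every odd prime. The main tool is a criterion for two finite sets of vectors to give, up to signs, the values of a function on $\mF_2^n$ and of its Fourier transform.
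\end{abstract}

\maketitle

\section{Introduction}

A $k$-subset $T$ of a group $G$ of order $v$ is called a {\it $(v,k,\lambda)$-difference set} if each non-identity element of $G$ can be written as $xy^{-1}$, with $x,y\in T$, in exactly $\lambda$ ways. The number $k-\lambda$ is the {\it order} of $T$, and $T$ is {\it trivial} if its order is at most~$1$. Difference sets are a principal obstacle to the classification of Schur groups. A difference set in an abelian group yields an S-ring of rank~$4$ over the corresponding generalized dihedral group, and this S-ring is rarely schurian \cite{PV,Ry}. Accordingly, the description of S-rings of small rank over dihedral $2$-groups by Muzychuk and Ponomarenko \cite[Section~12]{MP} uses the fact that a cyclic $2$-group has only trivial difference sets. In 1983, Lander \cite{La} predicted that a single cyclic Sylow subgroup is responsible for such facts.
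\medskip

{\bf Lander's conjecture.} {\it Suppose that an abelian group $G$ contains a non-trivial difference set, and a prime $p$ divides both $|G|$ and the order of this set. Then the Sylow $p$-subgroup of $G$ is not cyclic.}
\medskip

For cyclic $G$, this is Ryser's conjecture. Lander's conjecture is known to hold if $p$ is self-conjugate modulo the exponent of $G$ \cite{Tu,La}, and if the order of the set is a power of a prime greater than~$3$ \cite{LMS}.

A difference set is called {\it Hadamard} if $v=4(k-\lambda)$. Its parameters are then $(4u^2,2u^2\pm u,u^2\pm u)$. The known abelian examples come from a series of constructions completed by Chen \cite{ADJS,Xi,WX,Ch}, see also \cite{DJ}. In all of them $u=2^a3^bw^2$, and for $p\ge5$ the Sylow $p$-subgroup is elementary abelian. Non-abelian examples with $u=5$ were found by Smith \cite{Sm}. We show that once the $2$-part of the group is allowed to grow, only the obvious restriction survives.

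\begin{theorem}\label{t:main}
Let $K$ be a finite group. There exists an abelian $2$-group $P$ such that $K\times P$ contains a Hadamard difference set if and only if the odd part of $|K|$ is a square.
\end{theorem}

In particular, abelian Hadamard difference sets exist with $u$ having any prescribed odd part. The case of cyclic $K$ gives the following statement.

\begin{corollary}\label{c:lander}
Lander's conjecture is false for every odd prime $p$. Moreover, for every odd $m$ there is a Hadamard difference set in an abelian group whose Hall $2'$-subgroup is cyclic of order $m^2$.
\end{corollary}

Theorem~\ref{t:main} is deduced from a more precise result.

\begin{theorem}\label{t:precise}
Let $G$ be a group of order $2^cm^2$, where $m$ is odd. Let $q\ge2$ be a power of $2$ that does not divide $p+1$ for any prime divisor $p$ of $m$. Denote by $Z$ the subgroup generated by the elements $g^{q/2}$, where $g\in G$ is of order $q$. Suppose that $|Z|\ge 4m$. Then $G\times\mZ_2^n$ contains a Hadamard difference set for all sufficiently large $n\equiv c\pmod 2$.
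\end{theorem}

For example, the groups
$$
\mZ_9\times\mZ_8^4\times\mZ_2^n\qquad\text{and}\qquad \mZ_{25}\times\mZ_4^5\times\mZ_2^n
$$
violate Lander's conjecture for all large even $n$. In general, the bound $4m$ cannot be lowered below $m$ (Remark~\ref{r:turyn}).

Regard a subset of $G\times\mZ_2^n$ as a function $f$ on $\mF_2^n$ whose values are $\pm1$-vectors indexed by $G$. To be a Hadamard difference set is then a condition on the individual values of the Fourier transform $\hat f$. So we have to control the values of $f$ and $\hat f$ simultaneously. The following theorem, in which $R=\mZ[1/2]$, does this in complete generality.

\begin{theorem}\label{t:values}
Let $\cU$ and $\cX$ be finite subsets of $R^d$. Suppose that
\begin{enumerate}
\item[(1)] $\cU$ and $\cX$ generate the same $R$-module,
\item[(2)] there are positive $a_u,b_x\in R$ $(u\in\cU$, $x\in\cX)$ such that
\begin{equation}\label{e:gram}
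\sum_{u\in\cU}a_u=\sum_{x\in\cX}b_x=1\qquad\text{and}\qquad
\sum_{u\in\cU}a_u\,uu\tp=\sum_{x\in\cX}b_x\,xx\tp .
\end{equation}
\end{enumerate}
Then for all sufficiently large even $n$, there is a function $f:\mF_2^n\to\pm\cU$ such that all values of $\hat f$ belong to $\pm\cX$.
\end{theorem}

Conversely, if $n$ is even, then the sets of values of any $f:\mF_2^n\to R^d$ and of $\hat f$ satisfy (1) by the inversion formula, and (2) by the Parseval identity.

The only arithmetic input in the proof of Theorem~\ref{t:precise} is the classical relative difference set formed by an affine line, the one used in \cite[Section~12]{MP} to build S-rings of rank~$6$. Returning to S-rings, we find that a cyclic Sylow subgroup does not exclude the obstacle mentioned at the beginning.

\begin{corollary}\label{c:sring}
Let $K\ne1$ be an abelian group of odd square order. Then there is an abelian $2$-group $P$ such that the generalized dihedral group associated with $A=K\times P$ has a non-schurian S-ring of rank $4$ with basic set $A\setminus\{1\}$.
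\end{corollary}

Our proofs are constructive, but the values of $n$ that they give are enormous. They do not touch Ryser's conjecture or the case $p=2$ of Lander's conjecture, and do not decide whether all dihedral $2$-groups are Schur.

Several ingredients have earlier sources. Assembling a difference set from pieces by means of an elementary abelian $2$-group goes back to McFarland \cite{Mc} and was developed in \cite{DJ,Ap}. The functions in Section~\ref{s:real} are of Maiorana--McFarland type, and affine families of bent functions together with their duals were studied in \cite{CMP}. The recursion in that section was suggested by gate teleportation \cite{GC}. The substitution in Lemma~\ref{l:box} is the non-local box used by van Dam \cite{vD} to distribute a Boolean function between two parties.
\medskip

There are seven sections. Sections~\ref{s:back} and~\ref{s:orth} contain the facts we need on difference sets and on orthogonal matrices over $R$. Theorem~\ref{t:values} is proved in Section~\ref{s:real}. The sets $\cU$ and $\cX$ to which it is applied are constructed in Sections~\ref{s:sign} and~\ref{s:norm}. The remaining statements are proved in Section~\ref{s:proof}.
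\medskip

{\bf Notation.}
Throughout the paper, $R=\mZ[1/2]$, and $\mZ_n$ is the cyclic group of order~$n$.

The group of orthogonal $l\times l$ matrices over $R$ is denoted by $O_l(R)$. Vectors are columns, and $e_i$ is a standard basis vector. For real symmetric matrices, $A<B$ means that $B-A$ is positive definite.

An element of a group ring is identified with its vector of coefficients. For $X\subseteq G$ we set $\und X=\sum_{g\in X}g$. The linear extension of $g\mapsto g^{-1}$ is denoted by $x\mapsto x^*$.

A {\it space} is a set $V=\mF_2^k$ with the standard dot product. The Fourier transform of a scalar or vector valued function $h$ on $V$ is
$$
\hat h(y)=(F_Vh)(y)=|V|^{-1/2}\sum_{x\in V}(-1)^{x\cdot y}h(x).
$$
The matrix $F_V$ is an orthogonal involution, with entries in $R$ if $k$ is even.

A function $h$ is {\it bent} if $h$ and $\hat h$ take only the values $\pm1$. On a space of even dimension, $(-1)^{x_1x_2+x_3x_4+\cdots}$ is bent.

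\section{A background on difference sets}\label{s:back}

Let $T$ be a subset of a group $H$ and $\xi=\und H-2\und T$. Then
$$
\xi\xi^*=(|H|-4|T|)\und H+4\,\und T\,\und T^*.
$$
Therefore, $T$ is a Hadamard difference set if and only if $\xi\xi^*=|H|$. Applying the trivial character, we see that in this case $|H|$ is a square.

\begin{lemma}\label{l:slices}
Let $G$ be a finite group and $f:\mF_2^n\to\mZ G$. Suppose that all coefficients of all values of $f$ are $\pm1$, and $\hat f(y)\hat f(y)^*=|G|$ for all $y$. Then $G\times\mZ_2^n$ contains a Hadamard difference set.
\end{lemma}
\begin{proof}
Set $H=G\times\mZ_2^n$, and let $\xi\in\mZ H$ have the coefficient $f(x)_g$ at $(g,x)$. The character $x\mapsto(-1)^{x\cdot y}$ induces a homomorphism $\mR H\to\mR G$ that commutes with $*$ and takes $\xi$ to $2^{n/2}\hat f(y)$. These homomorphisms separate the elements of $\mR H$. Thus, $\xi\xi^*=2^n|G|=|H|$.
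\end{proof}

\begin{lemma}\label{l:weil}
Let $m$ and $q$ be as in Theorem~\ref{t:precise}, and $\zeta$ a primitive $q$th root of unity. Then there is $\theta\in\mZ[\zeta]$ such that $\theta\bar\theta=m$ and the elements $\theta$, $\bar\theta$ generate the unit ideal.
\end{lemma}
\begin{proof}
Let $p$ be a prime divisor of $m$, and $T$ an affine $\mF_p$-line in $\mF_{p^2}$ not containing~$0$. For $g\ne0$, the line $gT$ is parallel to $T$ if and only if $g\in\mF_p$. So in the group ring of $\mF_{p^2}^\times$ we have
$$
\und T\,\und T^*=p+\und{\mF_{p^2}^\times}-\und{\mF_p^\times}.
$$
The least power of $2$ not dividing $p+1$ divides both $q$ and $p^2-1$. A character $\chi$ of $\mF_{p^2}^\times$ of this order is non-trivial on the subgroup $\mF_p^\times$, whose index is $p+1$. Hence $\theta_p=\chi(\und T)$ lies in $\mZ[\zeta]$, and $\theta_p\bar\theta_p=p$.

Let $\theta$ be the product of the $\theta_p$, taken with the multiplicities of $p$ in $m$. Then $\theta\bar\theta=m$. A prime ideal containing $\theta$ and $\bar\theta$ contains $\theta_p$ and $\bar\theta_p$ for the prime $p$ below it. Its square then contains $p$. This is impossible, because odd primes are unramified in $\mZ[\zeta]$.
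\end{proof}

\section{Orthogonal matrices over $\mZ[1/2]$}\label{s:orth}

The main result of this section is a stable version of the Witt extension theorem.

\begin{theorem}\label{t:witt}
Let $N_1$ and $N_2$ be $l\times s$ matrices over $R$. Suppose that the rows of each of them generate $R^s$, and $N_1\tp N_1=N_2\tp N_2$. Then after appending sufficiently many zero rows to both matrices, we have $N_2=UN_1$ for an orthogonal matrix $U$ over $R$.
\end{theorem}

We prove it after three lemmas. The first of them is well known, cf.~\cite{AGR}.

\begin{lemma}\label{l:gen}
For $l\ge4$, the group $O_l(R)$ is generated by the signed permutation matrices and the reflection $\rho=I-2ww\tp$, where $w=\frac12(e_1+e_2+e_3+e_4)$.
\end{lemma}
\begin{proof}
Write the first column of a matrix in $O_l(R)$ as $2^{-j}y$ with integral $y$. If $j\ge1$, then $\sum y_i^2=4^j$ shows that the number of odd entries of $y$ is divisible by~$4$. Move four of them to the first positions and choose their signs so that their sum is $2$ modulo $4$. Then $\rho$ subtracts an odd integer from each of the four and changes no other entry. Repeating this, we decrease $j$, and eventually transform the column into $e_1$. The other columns now vanish in the first position, and we treat them in turn using only the remaining positions.
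\end{proof}

\begin{lemma}\label{l:dense}
If a system of linear equations with rational coefficients has a solution over $R$, then its solutions over $R$ are dense in the set of real solutions.
\end{lemma}
\begin{proof}
The real solution space of the homogeneous system has an integral basis, and $R$ is dense in $\mR$.
\end{proof}

\begin{lemma}\label{l:posdef}
Let $\Gamma$ be a positive definite symmetric matrix over $R$. Then
\begin{enumerate}
\item[(1)] $\Gamma=M\tp M$ for some rectangular matrix $M$ over $R$,
\item[(2)] $\frac12\Gamma<E<\frac32\Gamma$ for some symmetric matrix $E$ that is invertible over $R$.
\end{enumerate}
\end{lemma}
\begin{proof}
Over the reals, $\Gamma=T\tp\Delta T$ with $T$ unitriangular and $\Delta$ positive diagonal. Let $S$ be a unitriangular matrix over $R$ sufficiently close to $T$. Then $\Gamma=S\tp\Delta_1S$, where $\Delta_1$ is a matrix over $R$ close to $\Delta$. Being diagonally dominant, $\Delta_1$ is a sum of matrices $cyy\tp$, where $0\le c\in R$ and $y=e_i$ or $e_i\pm e_j$. Each such $c$ is a sum of squares in $R$. This proves (1).

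To prove (2), choose a diagonal matrix $\Delta_2$ whose diagonal entries are integer powers of $2$ and lie between those of $\frac23\Delta$ and $\frac43\Delta$. Then $E=S\tp\Delta_2S$ is as required.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:witt}]
The matrix $\Gamma=N_1\tp N_1$ is positive definite. Take $E$ as in Lemma~\ref{l:posdef} and set $C=\Gamma-E$. Then $-\frac12\Gamma<C<\frac12\Gamma$, whence $C\Gamma^{-1}C<\frac14\Gamma$.

For $i=1,2$, the equation $N_i\tp X=C$ is solvable over $R$ by the hypothesis on the rows. It also has the real solution $X=N_i\Gamma^{-1}C$, for which $X\tp X=C\Gamma^{-1}C$. By Lemma~\ref{l:dense}, there is a matrix $M_i$ over $R$ such that
$$
N_i\tp M_i=C\qquad\text{and}\qquad M_i\tp M_i<\tfrac14\Gamma .
$$
By Lemma~\ref{l:posdef}, we have $\Gamma-M_1\tp M_1-M_2\tp M_2=M_3\tp M_3$ for some $M_3$ over $R$. Set
$$
A_1=\begin{pmatrix}N_1\\0\\0\end{pmatrix},\qquad
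A_2=\begin{pmatrix}0\\N_2\\0\end{pmatrix},\qquad
M=\begin{pmatrix}M_1\\M_2\\M_3\end{pmatrix},\qquad Q_i=A_i-M.
$$
Then $A_i\tp A_i=M\tp M=\Gamma$ and $A_i\tp M=M\tp A_i=C$. It follows that $Q_i\tp Q_i=2E$ and $Q_i\tp A_i=E$. Consequently,
$$
U_i=I-Q_iE^{-1}Q_i\tp
$$
is a symmetric involution over $R$, and $U_iA_i=A_i-Q_i=M$. Thus, $A_2=U_2U_1A_1$, and it remains to permute the rows of $A_2$.
\end{proof}

\section{Functions on $\mF_2^n$: realizable matrices}\label{s:real}

In this section we show that the Fourier transform on a large space can imitate any orthogonal matrix over $R$.

\begin{definition}\label{d:real}
Let $V$ be a space of even dimension. A matrix $U$ acting on $\mR^V$ is {\it realizable} if there exist a space $A$ of even dimension and maps
$$
\varphi:V\oplus A\to V,\qquad \psi:A\to V,\qquad \varepsilon,\eta:V\oplus A\to\{\pm1\}
$$
such that for every $h\in\mR^V$, the function $f=\varepsilon\cdot(h\circ\varphi)$ satisfies
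\begin{equation}\label{e:real}
\hat f(v,a)=\eta(v,a)\,(Uh)(v+\psi(a)),\qquad v\in V,\ a\in A.
\end{equation}
\end{definition}

The four maps need not be linear, but they do not depend on $h$. Permutations of coordinates commute with the Fourier transform, so the position of $V$ among the coordinates of $V\oplus A$ is immaterial.

\begin{theorem}\label{t:real}
Let $V$ be a space of even dimension $k\ge2$. Then every matrix in $O_{|V|}(R)$ is realizable.
\end{theorem}

The key step is Lemma~\ref{l:conv}, which rests on the following statement.

\begin{lemma}\label{l:box}
Let $\delta:\mF_2^k\to\mF_2$ be any function. Then there exist $r\ge k$, permutations $\pi_t$ of $\mF_2^r$ indexed by $t\in\mF_2^k$, and functions $\alpha,\beta:\mF_2^r\times\mF_2^k\to\mF_2$ such that for every $y\in\mF_2^r$,
\begin{enumerate}
\item[(1)] $\pi_t(y)$, $\pi_t^{-1}(y)$, $\alpha(y,t)$ and $\beta(y,t)$ are affine functions of $t$,
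\item[(2)] the first $k$ coordinates of $y+\pi_t(y)$ form the vector $t$,
\item[(3)] $\delta(t)=\alpha(y,t)+\beta(\pi_t(y),t)$ for all $t$.
\end{enumerate}
\end{lemma}
\begin{proof}
Consider a system of equations in $x,y\in\mF_2^r$ of the form
\begin{equation}\label{e:box}
x_i+y_i=t_i\quad(i\le k),\qquad\qquad x_i+y_i=x_{a(i)}\,y_{b(i)}\quad(k<i\le r),
\end{equation}
where $a(i),b(i)<i$. Given $y$ and $t$, it determines $x_1,x_2,\ldots$ successively, and by induction each $x_i$ is affine in $t$ for fixed $y$. The same holds with $x$ and $y$ interchanged. So any such system defines permutations $\pi_t:y\mapsto x$ that satisfy (2) and the first half of~(1).

We choose the system step by step. Start with $r=k$ and write $\delta(t)=\delta(x+y)$ as a sum of monomials in the $x_i$ and $y_i$. Suppose that some monomial has at least two $x$-factors and at least two $y$-factors. Choose factors $x_a$ and $y_b$ in it, add to \eqref{e:box} the equation $x_i+y_i=x_ay_b$ with a new index $i$, and substitute $x_i+y_i$ for $x_ay_b$ in this monomial. The monomial is replaced by two monomials with fewer factors, and the sum still equals $\delta(t)$ on the solutions of the system. So the process terminates.

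Now every monomial has at most one $x$-factor or at most one $y$-factor. Let $\alpha$ be the sum of the monomials of the first kind, expressed through $y$ and $t$. Let $\beta$ be the sum of the others, expressed through $x$ and $t$. Both are affine in $t$, and (3) holds.
\end{proof}

\begin{lemma}\label{l:conv}
Let $V$ be a space of even dimension and $D$ a diagonal matrix on $\mR^V$ with diagonal entries $\pm1$. Then $F_VDF_V$ is realizable.
\end{lemma}
\begin{proof}
Let $V=\mF_2^k$, and write the diagonal entries of $D$ as $(-1)^{\delta(t)}$, $t\in V$. In the notation of Lemma~\ref{l:box}, define functions on $\mF_2^r\oplus\mF_2^r$ by
$$
f_t(w,y)=(-1)^{w\cdot\pi_t(y)+\alpha(y,t)} .
$$
The exponent is affine in $t$. Hence $f_t=\varepsilon\cdot(-1)^{t\cdot\varphi}$, where the maps $\varepsilon$ and $\varphi$ do not depend on $t$.

In the sum defining $\hat f_t(x,z)$, summation over $w$ leaves only the term with $y=\pi_t^{-1}(x)$. By statement (3) of Lemma~\ref{l:box}, this gives
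$$
\hat f_t(x,z)=(-1)^{\alpha(y,t)+z\cdot y}=(-1)^{\delta(t)}\,(-1)^{\beta(x,t)+z\cdot\pi_t^{-1}(x)} .
$$
The last exponent is affine in $t$. Let $v$ consist of the first $k$ coordinates of $z$, and let $a$ consist of the other $2r-k$ coordinates of $(x,z)$. By statement (2) of that lemma, $v$ enters the exponent only through the term $\sum_{i\le k}v_i(x_i+t_i)$. Therefore,
$$
\hat f_t(v,a)=\eta(v,a)\,(-1)^{\delta(t)}(-1)^{t\cdot(v+\psi(a))}
$$
for suitable $\eta$ and $\psi$ not depending on $t$. This is \eqref{e:real} for $U=F_VDF_V$ and the character $h(v)=(-1)^{t\cdot v}$, because $Uh=(-1)^{\delta(t)}h$. The characters span $\mR^V$, and we are done.
\end{proof}

\begin{lemma}\label{l:step}
Let $V=V_1\oplus V_2$, where both spaces are of even dimension, possibly zero. Given a permutation $\pi$ of $V_2$, define a matrix $T$ by
$$
(Th)(v_1,\pi(v_2))=|V_1|^{-1/2}\sum_{w\in V_1}(-1)^{v_1\cdot w}h(w,v_2).
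$$
If $U$ is realizable, then so is $TU$.
\end{lemma}
\begin{proof}
In this proof, $\pm$ stands for a sign that may depend on the argument, but not on $h$. Keep the notation of Definition~\ref{d:real} for $U$, and write $\psi=(\psi_1,\psi_2)$. Take a bent function $\kappa$ on $A\oplus V_2$, and define a function $f_1$ on $W=V\oplus A\oplus A\oplus V_2$ by
$$
f_1(v,a,b,c)=f(v,a)\,\kappa(b,c).
$$
Then $\hat f_1(v,a,b,c)=\pm(Uh)(v+\psi(a))$. So there is a diagonal $\pm1$-matrix $D$ on $\mR^W$, not depending on $h$, such that $g=D\hat f_1$ is given by
$$
g(v,a,b,c)=(-1)^{a\cdot b+c\cdot\pi(v_2+\psi_2(a))}\,(Uh)(v+\psi(a)).
$$
Let us compute $\hat g(v',a',b',c')$. Summation over $b$ and $c$ leaves only the terms with
$$
a=b'\qquad\text{and}\qquad \pi(v_2+\psi_2(a))=c',
$$
and contributes the factor $|A||V_2|=(|W|/|V_1|)^{1/2}$. These equalities determine $a$ and~$v_2$. Summing over $v_1$, we obtain
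$$
\hat g(v',a',b',c')=\pm(TUh)(v_1',c').
$$
In other words, $(F_WDF_Wf_1)(w)=\pm(TUh)(\operatorname{pr}w)$, where $\operatorname{pr}:W\to V$ is the projection onto the coordinates $(v_1',c')$.

By Lemma~\ref{l:conv}, the matrix $F_WDF_W$ is realizable. Let $A_0$, $\varphi_0$, $\psi_0$, $\varepsilon_0$ be the corresponding data, and set $f_2=\varepsilon_0\cdot(f_1\circ\varphi_0)$. Each value of $f_2$ is, up to sign, a value of $h$ at a point not depending on $h$. Moreover,
$$
\hat f_2(w,a_0)=\pm(TUh)(\operatorname{pr}w+\operatorname{pr}\psi_0(a_0)).
$$
This has the form \eqref{e:real}, with $\operatorname{pr}w$ in the role of $v$ and all other coordinates of $W\oplus A_0$ in the role of $a$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:real}]
The matrix $F_V\in O_{|V|}(R)$ is realizable with $A=0$. The set of realizable matrices is closed under left multiplication by each of the following:
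\begin{itemize}
\item diagonal $\pm1$-matrices (change $\eta$),
\item permutation matrices (Lemma~\ref{l:step} with $V_1=0$),
\item the matrix $T$ of Lemma~\ref{l:step} with $\dim V_1=2$ and $\pi$ the identity.
\end{itemize}
For the last matrix, $T(I-2e_0e_0\tp)T$ is the reflection in the vector $Te_0$, which has four entries $\frac12$ and all other entries zero. Since the listed matrices are of finite order, Lemma~\ref{l:gen} shows that their products exhaust $O_{|V|}(R)$. Thus, every element of $O_{|V|}(R)F_V=O_{|V|}(R)$ is realizable.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:values}]
Let $l\ge4$ be a power of $4$ such that all the numbers $la_u$ and $lb_x$ are integers. Let $M_1$ be the $l\times d$ matrix in which each $u\tp$ occurs $la_u$ times as a row, and define $M_2$ similarly for $\cX$. Then $M_1\tp M_1=M_2\tp M_2$.

The rows of $M_1$ and $M_2$ generate the same module, which is free because $R$ is a principal ideal domain. Let the rows of an $s\times d$ matrix $B$ form a basis of it. Then $M_i=N_iB$, where $N_1$ and $N_2$ satisfy the hypothesis of Theorem~\ref{t:witt}. So $M_1$ and $M_2$, with enough zero rows appended, differ by a left factor that is orthogonal over $R$.

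Denote by $M_i'$ the stack of $4^j$ copies of $M_i$. The Fourier transform of size $4^j$, applied to the copies, takes $M_i'$ to $2^jM_i$ with zero rows appended. Thus for large~$j$,
$$
M_2'=UM_1',\qquad U\in O_{4^jl}(R).
$$
Index the rows of these matrices by a space $V$, and regard $M_1'$ as a function $h:V\to\cU$. Then $Uh$ takes its values in $\cX$. By Theorem~\ref{t:real}, applied to each coordinate of $h$, the function $f=\varepsilon\cdot(h\circ\varphi)$ is as required for $n=\dim(V\oplus A)$. To increase $n$ by~$2$, multiply $f$ by a bent function of two new variables.
\end{proof}

\section{Submodules of the group ring: sign vectors}\label{s:sign}

Throughout this section, $m$ is odd and $\Omega$ is a finite set partitioned into blocks of the same even size $z\ge4m$. In the application, $\Omega$ is the group $G$ and the blocks are the left cosets of $Z$. Denote by $L_0$ (resp. $L_1$) the module of all vectors in $R^\Omega$ whose sum over every block lies in $mR$ (resp. equals $0$).

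\begin{theorem}\label{t:sign}
Let $L$ be an $R$-module such that $L_0\subseteq L\subseteq R^\Omega$, and let $\cU$ be the set of all vectors in $L$ with entries $\pm1$. Then
\begin{enumerate}
\item[(1)] $\cU$ generates $L$,
\item[(2)] if an $R$-linear combination of the matrices $xx\tp$, $x\in L$, has constant diagonal, then it is an $R$-linear combination of the matrices $uu\tp$, $u\in\cU$,
\item[(3)] $I=\sum_{u\in\cU}a_u\,uu\tp$ for some positive real numbers $a_u$.
\end{enumerate}
\end{theorem}

The proof follows two lemmas. We call a vector {\it thin} if it lies in $L$, its entries are $0,\pm1$, and the number of its non-zero entries in each block is even and at most~$2m$. The module $L_1$ is generated by the thin vectors $e_a-e_b$ with $a\ne b$ in one block; we call them {\it differences}. Permuting the entries of a vector within blocks changes it by an element of $L_1$, and so preserves thinness.

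Set $v\circ w=vw\tp+wv\tp$. Denote by $\cN$ the $R$-span of the matrices $v\circ w$, where $v$ and $w$ are thin and have disjoint supports. All matrices in $\cN$ have zero diagonal.

\begin{lemma}\label{l:thin}
The thin vectors generate $L$. Each of them lies in the $R$-span of $\cU$, and $\cN$ lies in the $R$-span of the matrices $uu\tp$, $u\in\cU$.
\end{lemma}
\begin{proof}
Every class of $R/mR$ contains an even integer between $0$ and $2m$. So every vector of $L$ is congruent modulo $L_0$ to a thin $0,1$-vector. The module $L_0$ is generated by the differences and by the $0,1$-vectors with $2m$ ones, all in one block. This proves the first statement.

Let $v$ and $w$ be thin with disjoint supports. In each block, an even number of positions lie outside both supports. Fill them with equally many entries $1$ and $-1$, and put zeros elsewhere, to get a vector $u_0\in L_1$. Then $u_{\sigma\tau}=u_0+\sigma v+\tau w$ belongs to $\cU$ for all $\sigma,\tau=\pm1$. We have
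$$
2v=u_{1,1}-u_{-1,1}\qquad\text{and}\qquad 4\,v\circ w=\sum_{\sigma,\tau}\sigma\tau\,u_{\sigma\tau}u_{\sigma\tau}\tp .
$$
Since $w=0$ is allowed, the other two statements follow.
\end{proof}

\begin{lemma}\label{l:diag}
Let $\Gamma$ be an $R$-linear combination of the matrices $xx\tp$, $x\in L$. If the diagonal of $\Gamma$ is zero, then $\Gamma\in\cN$.
\end{lemma}
\begin{proof}
All congruences below are modulo $\cN$. By Lemma~\ref{l:thin}, $\Gamma$ is a combination of matrices $v\circ w$ with thin $v$ and $w$. Since $z\ge4m$, the entries of $w$ can be permuted within blocks so that the support becomes disjoint from that of $v$. Hence $v\circ w\equiv v\circ w_1$ for some $w_1\in L_1$. Expand $w_1$ into differences, and for each of them move $v$ off its support in the same way. We see that $\Gamma$ is congruent to a combination of products of two differences.

If the two differences lie in distinct blocks, then their product is in $\cN$. For $a,b,c,d$ in one block, set $Q_{ab}=(e_a-e_b)(e_a-e_b)\tp$. Then
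\begin{equation}\label{e:four}
(e_a-e_b)\circ(e_c-e_d)=Q_{ad}+Q_{bc}-Q_{ac}-Q_{bd}.
\end{equation}
Thus, $\Gamma\equiv\sum\gamma_{ab}Q_{ab}$, where $\gamma_{ab}\in R$ and the sum is over the unordered pairs of distinct points in one block. Comparing the diagonals, we find that $\sum_b\gamma_{ab}=0$ for every $a$.

If $a,b,c,d$ are distinct, then the matrix \eqref{e:four} belongs to $\cN$. It follows that the class of
$$
P_a=\tfrac12(Q_{ab}+Q_{ac}-Q_{bc})
$$
does not change when $c$ is replaced by $d$. By symmetry, it does not depend on the choice of distinct points $b,c\ne a$ in the block of $a$. Therefore $Q_{ab}\equiv P_a+P_b$, and
$$
\Gamma\equiv\sum_a\Bigl(\sum_b\gamma_{ab}\Bigr)P_a=0.\qedhere
$$
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:sign}]
Statement (1) follows from Lemma~\ref{l:thin}. To prove (2), subtract a multiple of one matrix $uu\tp$ to make the diagonal zero, and apply Lemmas~\ref{l:diag} and~\ref{l:thin}.

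To prove (3), set $\cU_0=\cU\cap L_0$. Let $S$ be the set of multiples of $2m$ in the interval $[-z,z]$. It contains $0$ and a number greater than $z/2$, whose square exceeds $z$. So there is a probability distribution on $S$ that is symmetric about $0$, is positive at every point, and has second moment $z$.

Choose a random $u\in\cU_0$ as follows. Independently in each block, first choose the sum of the entries according to this distribution, and then choose uniformly a $\pm1$-pattern with this sum. If $a$ and $b$ lie in distinct blocks, then the mean of $u_au_b$ is $0$ by independence and symmetry. If $a\ne b$ lie in one block, then this mean is $(z-z)/(z(z-1))=0$. Thus, $I$ is a combination of the matrices $uu\tp$, $u\in\cU_0$, with all coefficients positive.

Finally, $L_0$ contains $mR^\Omega$. By statement (2) for $L_0$, the matrices $uu\tp$, $u\in\cU_0$, span over $\mR$ all symmetric matrices with constant diagonal. In particular, they span the sum of the matrices $uu\tp$ over $u\in\cU\setminus\cU_0$. Adding a small multiple of this linear relation to the expression for $I$, we obtain (3).
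\end{proof}

\section{Submodules of the group ring: elements of norm $m^2$}\label{s:norm}

In this section, $G$, $m$, $q$ and $Z$ are as in Theorem~\ref{t:precise}. For $y\in RG$, denote by $y^{[2]}$ the element obtained by squaring every coefficient of $y$. It is the diagonal of the matrix $yy\tp$.

\begin{theorem}\label{t:norm}
There is a finite set $\cY\subset RG$, closed under left multiplication by the elements of $G$, such that
\begin{enumerate}
\item[(1)] $yy^*=m^2$ for all $y\in\cY$,
\item[(2)] the $R$-span of $\cY$ contains $mg$ and $g-gz$ for all $g\in G$ and $z\in Z$,
\item[(3)] $\und G$ is an $R$-linear combination of the elements $y^{[2]}$, $y\in\cY$.
\end{enumerate}
\end{theorem}
\begin{proof}
The set $\cY$ consists of the left translates of the element $m=m\cdot1$ and of the elements \eqref{e:w} and \eqref{e:y} below. Its $R$-span $L$ is a left ideal of $RG$.

Let $g\in G$ be of order $q$, and $\iota=\frac12(1-g^{q/2})$. This is an idempotent, and $\iota g\mapsto\zeta$ defines an isomorphism from $\iota R\langle g\rangle$ onto $R[\zeta]$ that takes $*$ to complex conjugation. Let $\theta_g\in\iota R\langle g\rangle$ correspond to the number $\theta$ from Lemma~\ref{l:weil}. We include in $\cY$ the elements
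\begin{equation}\label{e:w}
w_g=m(1-\iota)+\theta_g^2\qquad\text{and}\qquad w_g^* .
\end{equation}
They satisfy (1), because $\theta_g\theta_g^*=m\iota$. The ideal $L$ contains $\iota w_g=\theta_g^2$ and $\iota w_g^*=(\theta_g^*)^2$. Since $\theta^2$ and $\bar\theta^2$ generate the unit ideal, $L$ contains $\iota$, and hence $1-g^{q/2}$. The elements $z\in G$ with $1-z\in L$ form a subgroup, because
$$
1-z_1z_2=(1-z_1)+z_1(1-z_2).
$$
This proves (2).

Let now $p$ be a prime divisor of $m$, and $h$ the $p$-part of $m$. A Sylow $p$-subgroup $S$ of $G$ has order $h^2$; fix a normal subgroup $H$ of $S$ of order $h$. We include in $\cY$ the elements
\begin{equation}\label{e:y}
y_b^{\pm}=\frac mh\,\bigl(h-\und H\pm b\und H\bigr),\qquad b\in S.
\end{equation}
They satisfy (1), because
$$
(h-\und H)^2=h^2-h\und H,\qquad (b\und H)(b\und H)^*=h\und H,\qquad (h-\und H)\und H=0.
$$
Denote by $M$ the $R$-span of the elements $y^{[2]}$, $y\in\cY$. It is a left ideal containing~$m^2$. Set $\mu=(m/h)^2$. Then
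$$
\tfrac12\bigl((y_b^+)^{[2]}+(y_b^-)^{[2]}\bigr)=\mu\,\bigl(h^2-2h+\und H+b\und H\bigr).
$$
Since $\mu h^2=m^2$, the ideal $M$ contains $\mu(\und H+b\und H-2h)$ for all $b\in S$. Taking $b=1$, we get $\mu(\und H-h)\in M$. Hence $\mu(b\und H-h)\in M$ for all $b\in S$. Summing over the $h$ cosets of $H$ in $S$, we obtain $\mu\und S-m^2\in M$. Thus $\mu\und S\in M$, and so $\mu\und G\in M$.

We have shown that the ideal $\{a\in R:\ a\und G\in M\}$ contains $m^2$ and, for each prime divisor $p$ of $m$, an integer coprime to $p$. Therefore it contains $1$, which proves~(3).
\end{proof}

\section{Proofs of the main results}\label{s:proof}

\begin{proof}[Proof of Theorem~\ref{t:precise}]
Replacing $G$ by $G\times\mZ_2$ if $c$ is odd, we can assume that $|G|=4^jm^2$. Take $\cY$ from Theorem~\ref{t:norm} and set $\cX=2^j\cY$. Then
\begin{equation}\label{e:norm}
xx^*=|G|\qquad\text{for all }x\in\cX.
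\end{equation}
Let $L$ be the $R$-span of $\cX$, and $\cU$ the set of $\pm1$-vectors in $L$. Partition $G$ into the left cosets of $Z$. Their size is even and at least $4m$, and $L\supseteq L_0$ by statement (2) of Theorem~\ref{t:norm}. So Theorem~\ref{t:sign} applies. In particular, $\cU$ and $\cX$ generate the same module. Let us regard \eqref{e:gram} as a linear system in the unknowns $a_u$ and $b_x$.

This system has a solution over $R$. Indeed, by statement (3) of Theorem~\ref{t:norm}, there are $b_x\in R$ such that all diagonal entries of $\Gamma=\sum b_xxx\tp$ are equal to $1$. By statement (2) of Theorem~\ref{t:sign}, we have $\Gamma=\sum a_uuu\tp$ with $a_u\in R$. Each of the matrices $\Gamma$, $uu\tp$, $xx\tp$ has trace $|G|$. Hence $\sum a_u=\sum b_x=1$.

The system also has a positive real solution. Indeed, \eqref{e:norm} means that for $x\in\cX$, the vectors $gx$, $g\in G$, form an orthogonal basis and have squared length $|G|$. So $\sum_g(gx)(gx)\tp=|G|\,I$. Since $G$ permutes $\cX$, it follows that
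$$
\frac1{|\cX|}\sum_{x\in\cX}xx\tp=I.
$$
Thus, we can take $b_x=1/|\cX|$ together with the numbers $a_u$ from statement (3) of Theorem~\ref{t:sign}; their sum is $1$ by comparison of the diagonals.

By Lemma~\ref{l:dense}, the system has a positive solution over $R$. So the hypothesis of Theorem~\ref{t:values} is satisfied. For all large even $n$, we obtain a function $f:\mF_2^n\to\pm\cU$ such that $\hat f$ takes its values in $\pm\cX$. In view of \eqref{e:norm}, Lemma~\ref{l:slices} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main} and Corollary~\ref{c:lander}]
The order of a group containing a Hadamard difference set is a square (Section~\ref{s:back}). This gives the ``only if'' part. Conversely, let the odd part of $|K|$ be $m^2$. Choose $q$ as in Theorem~\ref{t:precise} and $r$ such that $2^r\ge4m$. Then the group $G=K\times\mZ_q^r$ satisfies the hypothesis of that theorem, and we can take $P=\mZ_q^r\times\mZ_2^n$.

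Let $K=\mZ_{m^2}$ with $m>1$. Each prime divisor $p$ of $m$ divides both $|K\times P|$ and the order $|K\times P|/4$ of the difference set. However, the Sylow $p$-subgroup of $K\times P$ is cyclic.
\end{proof}

\begin{remark}\label{r:turyn}
Let $m=p^a>1$, let $q$ be the least power of $2$ not dividing $p+1$, and let $G=\mZ_{m^2}\times P$ with $P$ abelian of exponent $q$. Then the $2$-part of the exponent of $(G\times\mZ_2^n)/Z$ divides $p+1$, so that $p$ is self-conjugate modulo this exponent. In this situation, Turyn's bound \cite{Tu} says that $G\times\mZ_2^n$ can contain a Hadamard difference set only if $|Z|\ge m$. Thus for these groups and large $n$ of the right parity, Theorem~\ref{t:precise} is a converse to Turyn's bound up to the factor~$4$.
\end{remark}

\begin{proof}[Proof of Corollary~\ref{c:sring}]
Let $T$ be a Hadamard difference set in the group $A=K\times P$ given by Theorem~\ref{t:main}. Let $D=A\langle s\rangle$, where $s$ is an involution inverting $A$. The sets
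$$
\{1\},\qquad A\setminus\{1\},\qquad Ts,\qquad (A\setminus T)s
$$
are symmetric, and $(\und{Ts})^2=\und T\,\und T^*$ is a linear combination of $1$ and $\und A$. So they are the basic sets of an S-ring over $D$.

Suppose that this S-ring is schurian. Then the setwise stabilizer of $A$ in its automorphism group is $2$-transitive on $A$. It also preserves the Cayley graph with connection set $Ts$, which is the incidence graph of a symmetric design with the parameters of~$T$. By Kantor's theorem \cite{Ka}, a non-trivial $2$-transitive symmetric design is, up to complementation, the point-hyperplane design of a projective space, or has $11$, $176$ or $4^i$ points. In the first case, the number of points is coprime to the order of the design. However, $|A|$ is four times this order, is a square, and is not a power of~$2$. This contradiction completes the proof.
\end{proof}

\end{document}
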